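\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\DN}{\Delta_\infty^N}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\Large\bf Nonuniqueness for the planar infinity Laplace equation\\
with a nonnegative source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract.}\quad We construct a smooth function $f$ on the closed unit disc of $\R^2$,
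positive except at the origin, such that $\Delta_\infty u=f$ has a continuum of viscosity
solutions vanishing on the unit circle. The same is proved for the normalized infinity
Laplacian. Thus the uniqueness question of Peres, Schramm, Sheffield and Wilson for nonnegative
sources has a negative answer already in the plane. The proof rests on a family of planar
conservation laws and on a quantitative iteration which concentrates the source on smaller and
smaller sets.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded domain in $\R^n$. The infinity Laplacian and its normalized version are
\[
\Delta_\infty u=\langle D^2u\,Du,Du\rangle,\qquad \DN u=|Du|^{-2}\Delta_\infty u .
\]
We write $\cL$ for either of them, and consider viscosity solutions of
\begin{equation}\label{DP}
\cL u=f\ \text{ in }\Omega,\qquad u=u_0\ \text{ on }\partial\Omega .
\end{equation}
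Aronsson \cite{A67} found the equation with $f\equiv0$ in his study of absolute minimizers of
$\|Du\|_{L^\infty}$. Its basic theorem is due to Jensen \cite{J}.

\begin{thm}\label{jensen}
If $f\equiv0$, then \eqref{DP} has exactly one solution for every $u_0\in C(\partial\Omega)$.
Moreover the comparison principle holds: if $u,v\in C(\overline\Omega)$ satisfy
$\cL v\le f\le\cL u$ in $\Omega$ and $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$.
\end{thm}

Strictly positive sources were treated by Peres, Schramm, Sheffield and Wilson \cite{PSSW} for
$\DN$ (see also \cite{LW2,AS}), and by Lu and Wang \cite{LW1} for $\Delta_\infty$.

\begin{thm}\label{positive}
The conclusions of Theorem \ref{jensen} hold if $f\in C(\overline\Omega)$ and
$\min_{\overline\Omega}f>0$.
\end{thm}

When the data depend on $x$, existence is much better understood than uniqueness. Perron's method
produces extremal solutions under very weak hypotheses. Liu and Zhou \cite{LZ} carried this out
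for absolute minimizers of measurable Hamiltonians $H(x,p)$, and Lu and Wang \cite{LW3} for
\eqref{DP} with $\cL=\DN$. The method does not tell whether the extremal solutions coincide. For
\eqref{DP} they may differ when $f$ takes both signs \cite{PSSW,LW1}. The case lying between
Theorems \ref{jensen} and \ref{positive} is the following question.
\begin{quote}
\emph{Does \eqref{DP} have at most one solution whenever $f$ is continuous and $f\ge0$?}
\end{quote}
It was asked for $\DN$, on length spaces of finite diameter, in \cite[Section 8, Problem 2]{PSSW}.
For $\Delta_\infty$ it is recorded as open by Koch, Zhang and Zhou \cite{KZZ}.

We show that the answer is negative in the plane, even for a smooth source with a single zero.
Let $B_1$ be the unit disc of $\R^2$.

\begin{thm}\label{main}
There exist $f\in C^\infty(\overline{B_1})$, with $f(0)=0$ and $f>0$ elsewhere, and
$u,v\in C(\overline{B_1})$ such that
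\[
\cL v\le f\le\cL u\ \text{ in }B_1,\qquad u=v=0\ \text{ on }\partial B_1,\qquad u(0)>v(0).
\]
\end{thm}

\begin{thm}\label{continuum}
The functions in Theorem \ref{main} can be chosen so that, for every $c\in[v(0),u(0)]$, there is
a viscosity solution $w\in C(\overline{B_1})$ of
\[
\cL w=f\ \text{ in }B_1,\qquad w=0\ \text{ on }\partial B_1,\qquad w(0)=c .
\]
\end{thm}

The next two remarks compare these results, and their proofs, with the literature.

\begin{rem}
\begin{enumerate}
\item[(i)] The closest earlier results are the counterexamples in \cite{PSSW,LW1}. Their sources
change sign.
\item[(ii)] Armstrong and Smart \cite{AS} proved that their finite difference version of
$\DN u=f$ is uniquely solvable whenever $f\ge0$. They also proved uniqueness for $\DN u=f+c$ for
all but countably many constants $c$. By Theorem \ref{continuum}, the first result does not pass
to the continuum, and the exceptional set in the second can contain $0$ when $f\ge0$.
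\item[(iii)] A planar example lifts to higher dimensions: the function $w(x_1,|x'|-2)$ solves the
corresponding equation, as one sees by restricting test functions to meridian half-planes. In
dimension one $\DN u=u''$, and uniqueness holds.
\end{enumerate}
\end{rem}

\begin{rem}
\begin{enumerate}
\item[(i)] Our conservation laws are indexed by solutions of the heat equation. A link between the
planar infinity Laplacian and the heat equation was found by Aronsson \cite{A68}; see \cite{Br}
for a recent use. A different planar divergence structure, that of $\det D^2u$, is used in
\cite{KZZ}.
\item[(ii)] We pass from viscosity solutions to weak solutions by the device of Julin and Juutinen
\cite{JJ}. Lemma \ref{pointwise} follows the scheme of nonlinear potential estimates; see
\cite{DM}. Steering an iteration by a special function is an idea from martingale theory
\cite{Bu}, and building counterexamples from iterated microstructures is familiar from the theory
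of laminates \cite{CFM}.
\end{enumerate}
\end{rem}

We now describe the sections and the idea of the proof.

Section 2 shows that, in the plane, $\DN u$ is a divergence wherever $Du$ stays near a nonzero
vector. Section 3 deduces that a weakly concentrated source is felt only through its mass,
whatever its shape. This is the main obstacle, since we need a source which produces more
convexity in the supersolution $v$ than in the subsolution $u$.

There is one way around the obstacle. A source of negligible mass can create a conical minimum of
$v$, while $u$ hardly notices it, provided that $|Dv|\ll|Du|$. Unfortunately Theorem \ref{main}
requires $v$ to be the \emph{steeper} function. We therefore move part of the source to places
where the order of the slopes is reversed. Write $Dv=Du\,e^{a+ib}$ in complex notation. Section 4
introduces a function $\Phi(a,b)$ and states the key result: a pair with
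$\DN u>\Phi\,\DN v$ can be modified into a subsolution and a supersolution with a common source.
The point is that $\Phi(a,0)=e^{-a}<1$ for an interval of positive $a$.

Section 5 proves the iteration step. We concentrate the source on thin ellipses parallel to $Dv$.
By the conservation laws, the pair $(a,b)$ seen from the source then makes one step of a random
walk, in which $b$ diffuses and $a$ decreases. This lowers the mean of $\Phi$. When $b$ is almost
$0$, it is the different response of $u$ and $v$ to the ellipses which starts the walk. The gain
has to be quantitative, for otherwise $f$ might be unbounded near the origin.

Section 6 proves Theorems \ref{main} and \ref{continuum}. Section 7 poses a remaining problem, and
the Appendix constructs $\Phi$.

\section{Preliminaries}

From now on $n=2$. We identify $\R^2$ with $\mathbb C$ and put $P^\perp=iP$ and $B_r=B_r(0)$.
Inequalities involving $\cL$ are meant in the viscosity sense. At a critical point of a test
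function $\varphi$, the symbol $\DN\varphi$ means the largest eigenvalue of $D^2\varphi$ for
subsolutions and the smallest for supersolutions. Functions with $\DN u\ge0$ enjoy comparison with
cones from above and are locally Lipschitz \cite{CEG}. The letter $\beta\in(0,\frac12)$ denotes an
absolute exponent, which will be decreased finitely many times.

\begin{lem}\label{known}
Let $u\in C(\overline{B_1})$ with $|u|\le2$, and let $h$ be infinity harmonic with $h=u$ on
$\partial B_1$. There are absolute constants $\alpha,C>0$ such that:
\begin{enumerate}
\item[(i)] $\|h\|_{C^{1,\alpha}(B_{1/2})}\le C$;
\item[(ii)] if $0\le\DN u\le\gamma\le1$ in $B_1$, then $0\le h-u\le C\gamma^{1/3}$.
\end{enumerate}
\end{lem}

Part (i) is the theorem of Evans and Savin \cite{ES}. For (ii) see \cite{AS}. It also follows from
\cite{J}, which provides infinity subharmonic functions $h_\eta$ with $h-C\eta\le h_\eta\le h$ and
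$|Dh_\eta|\ge\eta$. For small $\eta$ one has $\DN(h_\eta+\eta h_\eta^2)\ge2\eta^3$, and comparison
gives (ii) with $\eta=\gamma^{1/3}$.

Put $E(x,t)=\inf_\ell t^{-1}\|u-\ell\|_{L^\infty(B_t(x))}$, where $\ell$ runs over affine
functions. Suppose that $u$ is $2$-Lipschitz in $B_r(x)$, and that $h$ is infinity harmonic there
with the same boundary values. Then Lemma \ref{known}(i) gives
\begin{equation}\label{excess}
E(x,t)\le C(t/r)^\alpha+t^{-1}\|u-h\|_{L^\infty(B_r(x))}\qquad(0<t\le r/2).
\end{equation}

\begin{lem}\label{holder}
If $0\le\DN u\le\Lambda$ and $\Lip u\le\Lambda$ in $B_1$, then
$\|Du\|_{C^\beta(B_{1/2})}\le C\Lambda$.
\end{lem}

\begin{proof}
We may take $\Lambda=1$. Lemma \ref{known}(ii) bounds the last term of \eqref{excess} by
$Cr^{4/3}/t$. The choice $r=t^{7/8}$ gives $E(x,t)\le Ct^\beta$, and Campanato's criterion applies.
\end{proof}

In particular, solutions with a continuous nonnegative source are $C^1$.

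Fix $p\ne0$. For $|P-p|<|p|$ write $P=pe^{w+i\theta}$ with $|\theta|<\pi/2$. To a polynomial
$k(w,\theta)$ with $k_w=k_{\theta\theta}$ we associate
\[
F_k(P)=k_\theta P-kP^\perp,\qquad h_k(P)=k_\theta+k_{\theta w}.
\]
The choices $k=\theta$, \ $\theta^2/2+w$ and $\theta^3/3+2w\theta-2\theta$ give, respectively,
\begin{equation}\label{three}
h_k=1,\qquad h_k=\theta,\qquad h_k=\theta^2+2w .
\end{equation}

\begin{lem}\label{laws}
Suppose that $\DN u=f$ and $|Du-p|<|p|$ in an open set, where $f\ge0$ is continuous. Then
$\dv F_k(Du)=h_k(Du)f$ there in the sense of distributions.
\end{lem}

\begin{proof}
We have $\partial_wF_k=h_kP-(k_w+k)P^\perp$ and $\partial_\theta F_k=(k_{\theta\theta}+k)P$. Hence
the symmetric part of $DF_k(P)$ is $h_k\,P\otimes P/|P|^2$. This proves the identity for smooth $u$.

In general we work locally. Adding a multiple of $\theta$ to $k$, we may assume that $h_k(Du)>0$.
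Let $u^\ep$ be the quadratic sup-convolution of $u$. For almost every $x$ there is $x'$ with
$|x'-x|\le C\ep$, $Du^\ep(x)=Du(x')$ and $\DN u^\ep(x)\ge f(x')$. The Hessians of the
mollifications of $u^\ep$ are bounded below and converge almost everywhere. So Fatou's lemma gives
\[
-\int F_k(Du^\ep)\cdot D\zeta\ge\int h_k(Du(x'))f(x')\zeta(x)\,dx
\qquad(0\le\zeta\in C_c^\infty).
\]
Letting $\ep\to0$ yields one inequality. Inf-convolutions yield the other.
\end{proof}

We write $F(P)=P-\theta P^\perp$ for the field given by $k=\theta$. We also use the metric
\[
\delta(P,P')=|w-w'|^{1/2}+|\theta-\theta'| .
\]
If $|p|=1$, $|P-p|,|P'-p|\le\frac12$ and $t=\theta-\theta'$, a direct computation gives
\begin{equation}\label{mono}
\begin{aligned}
(F(P)-F(P'))\cdot(P-P')&=(|P|-|P'|)^2+|P||P'|(2-2\cos t-t\sin t)\\
&\ge c\,\delta(P,P')^4\ge c'|P-P'|^4 .
\end{aligned}
\end{equation}

\section{Stability under concentration of the source}

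In this section $|p|=1$, and constants may depend on a given $\Lambda\ge1$. We denote by $\|f\|_*$
the supremum of $|\int fz|$ over the $1$-Lipschitz functions $z$ with compact support in the disc
under consideration.

\begin{lem}\label{compare}
Let $1\le R\le4$. Let $u_1,u_2\in C(\overline{B_R})$ agree on $\partial B_R$ and solve
$\DN u_i=f_i$, where $0\le f_i\in C(\overline{B_R})$. Suppose that one of them, called $u$,
satisfies $|Du-p|\le\frac14$ in $B_R$. Suppose that, for some $R'\ge0$, the other one, called $u'$,
satisfies $|Du'-p|\le\frac14$ for $|x|<R'$ and has source at most $\Lambda$ for
$|x|\ge R'-\frac14$. Assume that, for some $\sigma,\omega\ge0$,
\begin{equation}\label{weak}
\int(f_2-f_1-\sigma)z\ge-\omega\Lip z
\end{equation}
for all Lipschitz $z\ge0$ with compact support in $B_R$. Then:
\begin{enumerate}
\item[(i)] $\Lip u'\le C$ and $u_2\le u_1+C\omega^{1/4}$;
\item[(ii)] if $\sigma>0$ is small and $\omega\le\sigma^{14}$, then $u_2\le u_1-\sigma^4$ in
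$B_{R-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_0\in\partial B_R$. The function $-(16\Lambda+3)|x-x_0|+\Lambda|x-x_0|^2$ has slope at least
$3$ and $\DN=2\Lambda$ in $B_R$. So no vertical translate of it touches $u'$ from below in $B_R$.
Hence $u'(x_0)\le u'(x)+(16\Lambda+3)|x-x_0|$, and comparison with cones from above gives
$\Lip u'\le C$.

Take a cutoff $\zeta\in C_c^\infty(B_R)$ with $\zeta=1$ in $B_{R-1/2}$ and $|D\zeta|\le4$. Let
$0\le\eta\le\frac1{40}$, put $\psi=u_2-u_1+\eta\zeta$, and suppose that $\mu=\max\psi>0$. We claim
that, for a small $c_1>0$,
\begin{equation}\label{nearmax}
|Du'-p|\le\tfrac12\quad\text{on }\{\psi\ge(1-c_1)\mu\}.
\end{equation}
Let $x$ be a point of this set at which \eqref{nearmax} fails. Then $|x|\ge R'$ and
$\operatorname{dist}(x,\partial B_R)\ge c\mu$. By Lemma \ref{holder}, rescaled, we have
$|Du'-Du'(x)|\le\frac1{20}$ in $B_{c'\mu}(x)$. In this disc $\psi$ grows at rate at least
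$\frac1{10}$ in one of the directions $\pm(Du'(x)-p)$. So $\psi$ exceeds $\mu$ if $c_1$ is small.
This proves the claim.

By \eqref{nearmax} and Lemma \ref{laws}, we may test $\dv(F(Du_2)-F(Du_1))=f_2-f_1$ with
$(\psi-t)_+$ for $t\ge(1-c_1)\mu$. Put $I(t)=\int(\psi-t)_+$. From \eqref{mono}, \eqref{weak} and
Young's inequality we get
\begin{equation}\label{energy}
\sigma I(t)+c\int_{\{\psi>t\}}|Du_2-Du_1|^4\le C\omega+C\eta^{4/3}|\{\psi>t\}| .
\end{equation}
For $\eta=0$, Morrey's inequality gives $(c_1\mu)^4\le C\omega$. This proves (i).

For (ii) take $\eta=2\sigma^4$. If the conclusion fails, then $\mu\ge\sigma^4$. For
$(1-c_1)\mu\le t\le(1-c_1/2)\mu$ the Lipschitz bound gives $I(t)\ge c\sigma^{12}$. Thus $C\omega$
can be absorbed in \eqref{energy}, and $-I'\ge c\sigma^{-13/3}I$ on this interval. Integration
gives $c\sigma^{12}\le C\exp(-c\sigma^{-1/3})$, which is false for small $\sigma$.
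\end{proof}

\begin{defn}
Let $0\le\rho\le1$. A function $f\ge0$ is \emph{$\rho$-thin at $x$} if there is $d>0$ such that
\[
\int_{B_r(x)}f\le\rho\min\{r^2/d,\,d\}+\Lambda r^2\qquad(0<r\le\tfrac14).
\]
\end{defn}

\begin{lem}\label{pointwise}
Suppose that $\DN u=f$ and $|Du-p|\le\frac14$ in $B_{1/4}(x)$, where $f$ is continuous and
$\rho$-thin at $x$. Then
\[
|u(x+h)-u(x)-Du(x)\cdot h|\le C(\rho^\beta+|h|^\beta)|h|\qquad(|h|<\tfrac14).
\]
\end{lem}

\begin{proof}
Put $G(t)=\rho\min\{t/d,d/t\}+t$, so that $G(\lambda t)\le\lambda G(t)$ for $\lambda\ge1$. Rescale
$B_r(x)$ to $B_1$ and apply Lemma \ref{compare}(i), with $R'=0$, to $u$ and its infinity harmonic
replacement. It shows that they differ by at most $CrG(r)^{1/4}$. Now use \eqref{excess} with
$r=\lambda t$ and $\lambda=G(t)^{-1/10}$. If $G(t)$ is small, then $2t\le r<\frac14$ and
\[
E(x,t)\le C\lambda^{-\alpha}+C\lambda(\lambda G(t))^{1/4}\le CG(t)^\beta .
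\]
If $G(t)$ is not small, this bound is trivial. The slopes of the best affine approximations at
scales $t$ and $t/2$ therefore differ by at most $CG(t)^\beta$. They tend to $Du(x)$, and
$\sum_{j\ge0}G(2^{-j}|h|)^\beta\le C(\rho^\beta+|h|^\beta)$.
\end{proof}

\begin{prop}\label{stable}
There is $\rho_0(\Lambda)>0$ with the following property. Let $R\in\{3,4\}$, and let
$f,f'\in C(\overline{B_R})$ be positive and at most $\Lambda$ outside $B_2$. Suppose that $f+f'$ is
$\rho$-thin at each point of $B_{R-3/4}$ and that $\|f-f'\|_*\le\omega$, where
$\rho,\omega\le\rho_0$. Let $u,u'\in C(\overline{B_R})$ solve $\DN u=f$ and $\DN u'=f'$, with $u=u'$
on $\partial B_R$ and $|Du-p|\le\frac18$. Then $|u'-u|\le\frac1{100}$ and
\begin{equation}\label{stab}
|Du'-Du|\le C(\rho^\beta+\omega^\beta)\le\tfrac1{100}\quad\text{in }B_{R-1/2}.
\end{equation}
At a point of $B_2$ where $f+f'$ is $\rho'$-thin, the first inequality holds with $\rho'$ in place
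of $\rho$.
\end{prop}

\begin{proof}
For $0\le t\le1$ let $u^t$ be the solution with source $(1-t)f+tf'$ and the same boundary values.
By Theorem \ref{positive} and Lemma \ref{holder}, it depends continuously on $t$ in
$C^1_{\rm loc}$, and $u^0=u$.

Suppose that $|Du^t-Du|\le\frac18$ on $\overline{B_{R-1/2}}$. Then Lemma \ref{compare}(i) gives
$|u^t-u|\le C\omega^{1/4}$. Moreover both $u$ and $u^t$ satisfy the conclusion of Lemma
\ref{pointwise} at each point of $\overline{B_{R-1/2}}$: use that lemma in $B_{R-3/4}$, and Lemma
\ref{holder} elsewhere. Taking $|h|=\omega^{1/8}$, we obtain the stronger bound \eqref{stab} for
$u^t$. By continuity in $t$, it holds up to $t=1$. The last assertion follows from the same
pointwise argument.
\end{proof}

\begin{lem}\label{glue}
In Proposition \ref{stable} let $R=4$, and suppose that $\DN u=f$ and $|Du-p|\le\frac18$ in all of
$B_5$. Suppose that $f,f'\ge c_0>0$, and that \eqref{weak} holds for $f_2=f$ and $f_1=f'$, with a
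small $\sigma>0$ and with $\sigma^{14}$ in place of $\omega$. Then there is $\tilde u\in C(B_5)$
such that:
\begin{enumerate}
\item[(i)] $|\tilde u-u|\le1$, $\tilde u-u'$ is constant in $B_3$, and $\tilde u=u$ outside
$B_{9/2}$;
\item[(ii)] every $\varphi$ touching $\tilde u$ from above satisfies $\DN\varphi\ge c_0$ and
$|D\varphi|\ge\frac14$ at the contact point.
\end{enumerate}
\end{lem}

\begin{proof}
Put $u_*=\max\{u,u'-\sigma^4/2\}$ in $B_4$ and $u_*=u$ elsewhere. Since $u_*=u$ near $\partial B_4$,
we have $\DN u_*\ge c_0$. By Lemma \ref{compare}(ii), $u_*=u'-\sigma^4/2$ in $B_{7/2}$. In $B_{9/2}$
define
\[
\tilde u(x)=\max_{0\le t\le1/10}\{u_*(x-tp)+t/4\},
\]
and put $\tilde u=u$ elsewhere. Since $\partial_pu_*\ge\frac12$ in $B_{7/2}$ and outside $B_4$,
the function $\tilde u$ is continuous and satisfies (i). Since $0\le u_*-u\le\frac1{100}$, the
maximum is attained at some $t\le\frac1{50}$. Hence $\tilde u(x+t'p)\ge\tilde u(x)+t'/4$ for small
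$t'>0$, which gives $\partial_p\varphi\ge\frac14$. Finally, a translate of $\varphi$ touches $u_*$
from above.
\end{proof}

\section{A cost function and admissible pairs}

Fix $\chi\in C_c^\infty(\R^2)$ with $0\le\chi\le1$, $\chi=1$ in $B_{1/2}$ and $\{\chi>0\}=B_1$. Fix
a finite set $Y\subset\overline{B_1}$ which is $\frac1{100}$-dense in $\overline{B_1}$. We choose an
absolute constant $a_0\le-3$ such that
\begin{equation}\label{pits}
2+\pi_d,\qquad\text{where }\ \pi_d(x)=\frac{4e^{a_0}}d\sum_{z\in Y}\chi\Big(\frac{x-z}{4d}\Big),
\end{equation}
is $\rho_0(7)$-thin everywhere, with $\Lambda=7$, for every $d>0$. Put $\nu=\frac1{200}$. The next
lemma is proved in the Appendix.

\begin{lem}\label{cost}
There are $\kappa\in(0,\frac1{100})$ and a Lipschitz function $\Phi\ge\frac14$ on
$[a_0-2,3]\times(\R/2\pi\mathbb Z)$, smooth where $s:=|\sin b|>0$, with the following properties.
In (iii) and (iv), $x$ and $y$ are smaller than an absolute constant.
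\begin{enumerate}
\item[(i)] $\Phi(a,0)\ge e^{-a}$ for $a\ge0$, with equality for $\kappa\le a\le2\kappa$.
\item[(ii)] $\Phi(a,b)\ge\max\{1,e^{2a}\}$ if $a\ge\frac12$, or if $b=\pi$, or if $b=0$ and $a\le0$.
\item[(iii)] $\Phi(a+x,y)\le\Phi(a,0)+\Phi_a(a,0)x+Cx^2-c|y|$.
\item[(iv)] If $s>0$, then $\Phi_a-\Phi_{bb}\ge cs^{\nu-1}$, $|\Phi_{bb}|\le Cs^{\nu-1}$, and
\[
\Phi(a+x,b+y)\le\Phi+\Phi_ax+\Phi_by+\tfrac12\Phi_{bb}y^2+C(x^2+|xy|+s^{\nu-2}|y|^3).
\]
\end{enumerate}
\end{lem}

For nonzero vectors $P$ and $Q=Pe^{a+ib}$ we write $\Phi[P,Q]=\Phi(a,b)$. We shall use three more
absolute constants, chosen in this order: a large $K$, an exponent $T\ge100/\beta$, and a small
$m_0>0$. For $M>0$ we always put
\[
m=\min\{M,m_0\}.
\]
Constants do not depend on $m_0$, except in Proposition \ref{complete} and Section 6.

\begin{defn}\label{adm}
Let $M>0$ and $0<\sigma\le m^T$. A pair $u,v\in C^1(B_5)$ is \emph{$(M,\sigma)$-admissible} if:
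\begin{enumerate}
\item[(i)] $\DN u=f$ and $\DN v=g$, where $f,g$ are continuous, $0<f,g\le1$ and $\Lip g\le1$;
\item[(ii)] $|Du-p|\le\frac1{50}$ and $|Dv-q|\le\frac1{50}|q|$ for some vectors $p,q$ with $|p|=1$
and $a_0-1\le\log|q|\le2$;
\item[(iii)] $f\ge(\Phi[Du,Dv]+M)g+K\sigma$ in $B_5$, and $g\le\sigma$ outside $B_1$.
\end{enumerate}
\end{defn}

\begin{defn}
Let $A\ge10$. A pair $(\tilde u,\tilde v)$ is \emph{$A$-separated at $x$} if there is a constant
$c\in(0,A]$ with $\cL\tilde v\le c\le\cL\tilde u$ in $B_{1/A}(x)$. An \emph{$A$-completion} of an
admissible pair $(u,v)$ is a pair $\tilde u,\tilde v\in C(B_5)$ which equals $(u,v)$ outside
$B_{9/2}$, differs from it by at most $A$, and is $A$-separated at each point of $B_{19/4}$.
\end{defn}

We shall use a simple criterion. Suppose that, in a disc of radius $\sigma^C$ about $x$, we have
$\DN u=f$, $\DN v=g>0$, $|Du|\ge\frac12$, $\|g\|_{C^\beta}+\|Dv\|_{C^\beta}\le\sigma^{-C}$ and
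\begin{equation}\label{crit}
f\ge\max\{1,|Dv|^2/|Du|^2\}\,g+\sigma .
\end{equation}
Then $(u,v)$ is $\sigma^{-C'}$-separated at $x$. Indeed $\cL v$ equals $g$ or $|Dv|^2g$, and
$\cL u\ge\cL v+\sigma/4$, so one may take $c=\cL v(x)+\sigma/8$.

\begin{lem}\label{terminal}
An $(M,\sigma)$-admissible pair has a $\sigma^{-C}$-completion if $M\ge e^5$, or $\log|q|\ge1$, or
$\log|q|\le a_0$.
\end{lem}

\begin{proof}
In the first two cases \eqref{crit} holds, by Lemma \ref{cost}(ii) in the second. So the pair is
its own completion.

Let $\log|q|\le a_0$ and $d=\sigma^{15}$. Put $\phi(r)=(r^2+d^2)/2d$ for $r\le d$ and $\phi(r)=r$
for $r\ge d$. Define
\[
v_z(x)=v(z)+4|q|\big(\phi(|x-z|)-\tfrac1{10}\big),\qquad
\tilde v=\min\big\{v,\min_{z\in Y}v_z\big\}.
\]
We have $v_z<v$ for $|x-z|\le\frac1{100}$ and $v_z>v$ for $|x-z|>\frac15$. So $\tilde v<v$ on
$\overline{B_1}$ and $\tilde v=v$ outside $B_2$. Consequently $\DN\tilde v\le4e^{a_0}/d$
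everywhere, and $\DN\tilde v\le\sigma$ at distance more than $d$ from $Y$. Also
$\Lip\tilde v\le\frac14$.

Let $f'=f-K\sigma/2+\pi_d$. Since $\int\pi_d\le Cd$, the choice \eqref{pits} allows us to apply
Lemma \ref{glue}. The resulting $\tilde u$ satisfies $\DN\tilde u\ge\sigma$ everywhere, and
$\DN\tilde u\ge4e^{a_0}/d$ at distance less than $2d$ from $Y$. Thus on each disc of radius $d/2$
we have $\DN\tilde v\le c\le\DN\tilde u$ with $c=\sigma$ or $c=4e^{a_0}/d$. The bounds on the
slopes give $\Delta_\infty\tilde v\le c/16\le\Delta_\infty\tilde u$ as well.
\end{proof}

The heart of the paper is the following step, proved in Section 5.

\begin{prop}\label{step}
Let $(u,v)$ be $(M,\sigma)$-admissible, with $M<e^5$ and $a_0<\log|q|<1$. If every
$(M+m^{1.99},m^T)$-admissible pair has an $A$-completion, then $(u,v)$ has a
$\sigma^{-C}A$-completion.
\end{prop}

\begin{prop}\label{complete}
Every $(M,\sigma)$-admissible pair has an $A$-completion with
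\[
\log A\le Cm^{-0.99}\log(1/\sigma).
\]
\end{prop}

\begin{proof}
Iterate the map $M\mapsto M+\min\{M,m_0\}^{1.99}$. While $M\le m_0$, it doubles $M$ in at most
$2M^{-0.99}$ steps. So it reaches $e^5$ in at most $Cm^{-0.99}$ steps. The second parameter never
falls below $\sigma$. Backward induction, using Lemma \ref{terminal} and Proposition \ref{step},
gives the result.
\end{proof}

\section{Proof of Proposition \ref{step}}

We keep the notation of Definition \ref{adm}. Put
\[
L=\log(1/m),\qquad\ep=\sigma^{T},\qquad J=\lceil\ep^{-T}\rceil .
\]
Then $\sigma^\beta\le m^{100}$, $\ep^\beta\le\sigma^{100}$ and $J^{-\beta}\le\ep^{100}$. The results
of Section 3 will be applied to $u$ and to $v/|q|$, with a $\Lambda$ depending only on $a_0$ and
$\Phi$.

\medskip
\noindent{\bf Step 1. The new sources.} Consider the squares $S$ of a grid of side $\ep$ which meet
$\overline{B_1}$. Let $x_S$ be the centre of $S$, and set
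\begin{gather*}
p_S=Du(x_S),\qquad q_S=Dv(x_S)=p_Se^{a_S+ib_S},\qquad s=|\sin b_S|,\\
\gamma_S=\Phi(a_S,b_S)+M,\qquad\mu_S=\int_S(g+\sigma)\in[\sigma\ep^2,2\ep^2],
\end{gather*}
where $|b_S|\le\pi$. We distinguish three types of squares.
\begin{itemize}
\item Type I: $s>m^{1.96}$. Put $\tau=sm^\nu$.
\item Type II: $s\le m^{1.96}$, $a_S>0$ and $\cos b_S>0$. Put $\tau=m^{0.51}$.
\item Type 0: all other squares. For these, Lemma \ref{cost}(ii) gives
\begin{equation}\label{type0}
\gamma_S\ge\max\{1,e^{2a_S}\}+m/2 .
\end{equation}
\end{itemize}
For $S$ of type 0, let $g_S$ be the multiple of $\chi(6(x-x_S)/\ep)$ with integral $\mu_S$, and let
$f_S=\gamma_Sg_S$.

Squares of types I and II are called \emph{active}. For them $m^2\le\tau\le m^\nu$. Divide the
square of side $\ep/3$ concentric with an active $S$ into $J^2$ equal small squares, and let $Z_S$
be the set of their centres. For $z\in Z_S$ and $X\in\R^2$ put
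\[
\Theta_z(X)=z+d\,(X_1+i\tau X_2)\frac{q_S}{|q_S|},\qquad
g_S=\frac{|q_S|\tau^2}d\sum_{z\in Z_S}\chi\circ\Theta_z^{-1}.
\]
The length $d=d_S$ is determined by
\begin{equation}\label{mass}
\mu_S=\int g_S=J^2|q_S|\tau^3d\int\chi ,
\end{equation}
so that $\sigma^C\le d\le J^{-2}$. We also put
\[
f_S=\Gamma g_S+\eta_S,\qquad
\eta_S(x)=\frac{2Km^T}d\sum_{z\in Z_S}\chi\Big(\frac{x-z}{10d}\Big).
\]
Note that $\int\eta_S\le m^{20}\mu_S$. For the moment $\Gamma$ is any continuous function on the
union of the supports of the active $g_S$ such that, for each active $S$,
\begin{equation}\label{Gamma}
|\Gamma-\gamma_S|\le\tfrac14\ \text{ on }\operatorname{supp}g_S,\qquad\int f_S=\gamma_S\mu_S .
\end{equation}
Finally define
\[
f^0=f-(\Phi[Du,Dv]+M)g-K\sigma/2,\qquad f'=f^0+\sum_Sf_S,\qquad g'=2\sigma+\sum_Sg_S .
\]
We have $K\sigma/2\le f^0\le1$. Let $u',v'$ solve $\DN u'=f'$ and $\DN v'=g'$ in $B_4$, with boundary
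values $u$ and $v$.

\medskip
\noindent{\bf Step 2. Gradient bounds and the choice of $\Gamma$.} Put
\[
\hat f=f^0+\sum_S\gamma_S(g+\sigma)\mathbf 1_S,\qquad\hat g=2\sigma+\sum_S(g+\sigma)\mathbf 1_S .
\]
Lemma \ref{holder} shows that $\hat f-f=-K\sigma/2+O(\sigma)$, with a constant independent of $K$.
Hence, for large $K$,
\begin{equation}\label{hat}
\sigma\le f-\hat f\le K\sigma,\qquad\sigma\le\hat g-g\le3\sigma,\qquad
\|f'-\hat f\|_*+\|g'-\hat g\|_*\le C\ep .
\end{equation}
The last bound holds because mass is moved only within the squares.

Near each centre, $f_S$ and $g_S$ are supported in a disc of radius $10d$ and are at most
$C\tau^2/d$. Their mass in that disc is at most $C(\ep/J)^2$, and the centres are $\ep/3J$ apart.
So $f+f'$ and $g+g'$ are $Cm^{2\nu}$-thin everywhere. They are $0$-thin in squares of type 0. They
are $Cd/t$-thin at the points of an active $S$ whose distance from $Z_S$ is at least $t\ge20d$.
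Proposition \ref{stable} now gives $|Du'-p|\le\frac18$ and $|Dv'-q|\le\frac18|q|$ in $B_{7/2}$, and
\begin{equation}\label{grad}
|Du'-p_S|+|Dv'-q_S|\le
\begin{cases}
Cm^\beta&\text{in every }S,\\
C\sigma^\beta&\text{in $S$ of type 0},\\
C\sigma^\beta+C(d/t)^\beta&\text{in active $S$, at distance $\ge t$ from }Z_S .
\end{cases}
\end{equation}

Consider the map $\Gamma\mapsto\Phi[Du',Dv']+M_S$, where the constants $M_S$ are chosen to keep the
integral condition in \eqref{Gamma}. By \eqref{grad}, it sends the closed convex set defined by
\eqref{Gamma} into itself. By Lemma \ref{holder} and uniqueness, it is continuous and compact.
Schauder's theorem provides a fixed point. So we may assume that
\begin{equation}\label{fixed}
\Gamma=\Phi[Du',Dv']+M_S\quad\text{on }\operatorname{supp}g_S .
\end{equation}
We claim that
\begin{equation}\label{claim}
M_S\ge M+m^{1.99}\quad\text{for every active }S .
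\end{equation}
We postpone the proof of \eqref{claim} and first deduce the proposition.

\medskip
\noindent{\bf Step 3. The completion.} By \eqref{hat}, Lemma \ref{glue} applies with
$c_0=K\sigma/2$ and provides $\tilde u$. By \eqref{hat} and Lemma \ref{compare}(ii), we have
$v'\le v-c\sigma^4$ in $B_{7/2}$. Put $\tilde v=\min\{v,v'+c\sigma^4/2\}$ in $B_4$ and $\tilde v=v$
elsewhere. In $B_3$ the pair $(\tilde u,\tilde v)$ differs from $(u',v')$ by constants.

Outside $\overline{B_2}$ we have $\cL\tilde u\ge K\sigma/32$ and $\cL\tilde v\le C\sigma$, where $C$
is independent of $K$ by Lemma \ref{compare}(i). For large $K$ the pair is therefore separated
there. In $B_3$, outside the discs $B_d(z)$ with $z\in Z_S$, the pair $(u',v')$ satisfies
\eqref{crit}. This follows from $f^0\ge K\sigma/2$, together with \eqref{type0} and \eqref{grad} in
squares of type 0. The H\"older bounds needed in the criterion hold by Lemma \ref{holder}.

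For an active $S$ and $z\in Z_S$, consider the rescaled pair
\[
\frac{u'(z+dx)}{d|p_S|},\qquad\frac{v'(z+dx)}{d|p_S|}\qquad(x\in B_5).
\]
It is $(M+m^{1.99},m^T)$-admissible. Indeed its sources are $O(\tau^2)$, and the second has
Lipschitz constant $O(\tau)$. Condition (ii) follows from \eqref{grad}. Condition (iii) follows
from \eqref{fixed} and \eqref{claim}, the term $Km^T$ being supplied by $\eta_S$. In each of the
disjoint discs $B_{5d}(z)$ we insert a rescaled $A$-completion of this pair. Since $d\ge\sigma^C$,
the result is a $\sigma^{-C}A$-completion of $(u,v)$.

\medskip
It remains to prove \eqref{claim}. Fix an active $S$, and write $\E\phi=\mu_S^{-1}\int\phi\,g_S$.
In $S$ put
\begin{gather*}
Du'=p_Se^{w_1+i\theta_1},\qquad Dv'=q_Se^{w_2+i\theta_2},\qquad
\delta_j=|w_j|^{1/2}+|\theta_j|\le Cm^\beta,\\
a=a_S+w_2-w_1,\qquad b=b_S+\theta_2-\theta_1 .
\end{gather*}
Then $\Gamma=\Phi(a,b)+M_S$ and $|\E\Gamma-\gamma_S|\le m^{20}$. So \eqref{claim} will follow from
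\begin{equation}\label{gain}
\E\,\Phi(a,b)\le\Phi(a_S,b_S)-m^{1.98}.
\end{equation}
We need three lemmas. Let $S'$ be the square of side $\ep/2$ concentric with $S$.

\begin{lem}\label{balance}
We have
\begin{equation}\label{bal}
|\E\theta_2|+|\E(\theta_2^2+2w_2)|+|\E\Gamma\theta_1|+|\E\Gamma(\theta_1^2+2w_1)|\le Cm^{20}.
\end{equation}
Moreover, for $W\in\{u',v'\}$ and $|h|\le J^{-3/2}$,
\begin{equation}\label{transl}
\frac1{\mu_S}\int_{S'}\delta\big(DW(x+h),DW(x)\big)^4dx
\le C\,\E|W(\cdot+h)+W(\cdot-h)-2W|+Cm^{20}|h| .
\end{equation}
\end{lem}

\begin{proof}
We treat $u'$; the proof for $v'$ is the same. In each small square of each active square, replace
$f_S$ by a smooth bump which has the same mass and fills the inscribed disc. This turns $f'$ into a
source $\bar f\le C$ with $\|\bar f-f'\|_*\le C/J$. Let $\bar u$ be the corresponding solution in
$B_3$ with boundary values $u'$.

By Proposition \ref{stable}, $|D\bar u-Du'|\le CJ^{-\beta}$ at the points of $B_2$ whose distance
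from all centres is at least $J^{-3/2}$. The other points fill an area of at most $C\ep^{-2}/J$. By
Lemma \ref{holder}, $\|D\bar u\|_{C^\beta(B_2)}\le C$. Using also \eqref{grad} at a corner of $S$,
we obtain
\begin{equation}\label{bar}
\|D\bar u-Du'\|_{L^1(B_2)}+\|Du'(\cdot+h)-Du'\|_{L^1(S)}\le CJ^{-\beta},\qquad
\sup_S|D\bar u-p_S|\le C\sigma^\beta .
\end{equation}
Take a cutoff $\zeta\in C_c^\infty(S)$ with $\zeta=1$ on $S'$ and $|D\zeta|\le C/\ep$. Apply Lemma
\ref{laws} with $p=p_S$ to $u'$ and $\bar u$, for the last two choices in \eqref{three}. This gives
\[
\Big|\int\zeta\,h_k(Du')f'-\int\zeta\,h_k(D\bar u)\bar f\Big|\le CJ^{-\beta}/\ep\le\sigma\mu_S .
\]
The contributions of $f^0$ to the two integrals differ by $O(J^{-\beta})$, and
$|h_k(D\bar u)|\le C\sigma^\beta$ in $S$. Hence $|\int h_k(Du')f_S|\le C\sigma^\beta\mu_S$, which
gives \eqref{bal}.

Next put $\psi=u'(\cdot+h)-u'$ and $\mathcal F=F(Du'(\cdot+h))-F(Du')$. Lemma \ref{laws} yields
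\[
\int\zeta\,\mathcal F\cdot D\psi=\int f'(x)\big[(\zeta\psi)(x)-(\zeta\psi)(x-h)\big]dx
-\int\psi\,\mathcal F\cdot D\zeta .
\]
By \eqref{bar}, the last integral and the contribution of $f^0$ are $O(|h|J^{-\beta}/\ep)$. On the
support of $f_S$, the bracket is the second difference of $u'$. The contribution of $\eta_S$ is
thus $O(m^{20}\mu_S|h|)$, and \eqref{transl} follows from \eqref{mono}.
\end{proof}

Let $\lambda_0$ be the normalized Lebesgue measure on $\mathcal R=\bigcup_{z\in Z_S}\Theta_z(B_3)$.
Then $\E\phi\le C\int\phi\,d\lambda_0$ for $\phi\ge0$.

\begin{lem}\label{upper}
We have $\|\delta_1\|_{L^4(\lambda_0)}+\|\delta_2\|_{L^4(\lambda_0)}\le C\tau L^2$. If $S$ is of
type I, then $\|\delta_1\|_{L^4(\lambda_0)}\le C\tau m^{\nu/2}L^2$.
\end{lem}

\begin{proof}
We estimate $\delta_1$. Let $\xi=p_S/|p_S|$. Put $\varsigma=\tau^2m^\nu$ for type I and
$\varsigma=\tau^2$ for type II. A line parallel to $\xi$ meets each ellipse $\Theta_z(B_3)$ in a
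segment of length at most $6d\varsigma/\tau^2$. By \eqref{mass}, $|\mathcal R|$ is comparable to
$\mu_Sd/\tau^2$.

For $0<r\le J^{-3/2}$, let $\lambda_r$ be the average of the translates of $\lambda_0$ by $t\xi$,
$|t|\le r$. It is supported in $S'$ and has density at most $C\varsigma/(r\mu_S)$. Put
$N(r)=\|\delta_1\|_{L^4(\lambda_r)}$. Since $|\xi\cdot(Du'-p_S)|\le C\delta_1^2$, we have
\[
\E|u'(\cdot+r\xi)+u'(\cdot-r\xi)-2u'|\le CrN(r)^2 .
\]
The measure $\lambda_{2r}$ is the mean of the translates of $\lambda_r$ by $\pm r\xi$. So the
triangle inequality and \eqref{transl} give
\begin{equation}\label{tele}
N(r)\le N(2r)+C\varsigma^{1/4}\big(N(r)+m^{10}\big)^{1/2}.
\end{equation}
We use this for the $O(L)$ dyadic values of $r$ between $dm^T$ and $dm^{-T}$.

For the smallest $r$, Lemma \ref{holder} at scale $d$ gives $N(0)\le N(r)+m^{10}$. For the largest
$r$, all but a fraction $Cm^{T/2}$ of $\lambda_r$ lies at distance at least $dm^{-T/2}$ from $Z_S$.
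So \eqref{grad} gives $N(r)\le m^{10}$. Let $N_*$ be the maximum of $N$ over these dyadic values.
Summing \eqref{tele}, we get $N_*\le m^{10}+CL\varsigma^{1/4}(N_*+m^{10})^{1/2}$. As
$\varsigma\ge m^5$, it follows that $N(0)\le C\varsigma^{1/2}L^2$.

For $\delta_2$ use $v'$, $\xi=q_S/|q_S|$ and $\varsigma=\tau^2$.
\end{proof}

Put $\delta_*=\delta_2$ for type I and $\delta_*=\delta_1+\delta_2$ for type II. In the second case
$|\Phi(a,b)-\Phi(a_S,0)|\le C(|b|+\delta_*^2)$, and so Lemma \ref{upper} gives
\begin{equation}\label{osc}
|\Gamma-\gamma_S|\le C\big(|b|+\delta_*^2+\E|b|+\tau^2L^4\big).
\end{equation}

\begin{lem}\label{lower}
If $S$ is of type I, then $\E|\theta_2|\ge c\tau L^{-8}$. If $S$ is of type II, then
$\E|b|\ge m^{1.955}$.
\end{lem}

\begin{proof}
We first improve the integrability of $\delta_*$. Let $W=v'$; for type II we also allow $W=u'$, and
note that $|b_S|\le\tau$. Let $h=\Theta_z(H)-z$ with $|H|\le2$. Then $h\cdot DW$ differs from a
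constant by at most $Cd|H|(\delta_*^2+\tau\delta_*)$. By Lemma \ref{upper}, the right side of
\eqref{transl} is at most $Cd\tau^2L^4|H|$. Put $\varrho_z=1+\tau^{-1}\delta_*\circ\Theta_z$. By
\eqref{mass}, we obtain
\[
J^{-2}\sum_z\int_{B_1}|\varrho_z(X+H)-\varrho_z(X)|^4dX\le CL^4|H|,\qquad
J^{-2}\sum_z\int_{B_1}\varrho_z^4\le CL^8 .
\]
Integrate the first bound against $|H|^{-2-28/30}dH$. It follows that the average over $z$ of
$\|\varrho_z\|_{W^{7/30,4}(B_1)}^4$ is at most $CL^8$. The fractional Sobolev embedding gives
\begin{equation}\label{good}
\|\varrho_z\|_{L^{15/2}(B_1)}\le CL^2\quad\text{for at least half of the }z\in Z_S .
\end{equation}
Fix such a $z$. By H\"older's inequality, every $\phi$ with $|\phi|\le C\varrho_z$ satisfies
\begin{equation}\label{interp}
\int\varrho_z^2|\phi|\chi\,dX\le CL^5\Big(\int|\phi|\chi\,dX\Big)^{9/13}.
\end{equation}

Rotate so that $q_S$ is a positive real number. Let $W=v'/|q_S|$ or, for type II, $W=u'/|p_S|$.
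Write $DW=e^{w+i\theta}$, so that $\theta=\theta_2$ or $\theta=\theta_1-b_S$. With
$\varrho=\varrho_z$, we have on $\Theta_z(B_1)$
\[
F(DW)=\big(\partial_1W+\theta^2+O(\tau^4\varrho^4),\ \tfrac13\theta^3+O(\tau^5\varrho^5)\big),
\qquad\partial_2W=\theta+O(\tau^3\varrho^3).
\]
Fix $\Xi\in C_c^\infty(B_1)$ with $\int\chi\,\Xi_2\,dX=1$, where subscripts denote derivatives in
$X$. We test $\dv F(DW)=\DN W$ with $\Xi_2\circ\Theta_z^{-1}$. Integration by parts gives
$\int\partial_1W\,\Xi_{12}\,dX=\tau\int\partial_2W\,\Xi_{11}\,dX$. With $\hat\theta=\theta/\tau$ and
\eqref{good}, we arrive at
\begin{equation}\label{test}
\frac d{\tau^2}\int\DN W\;\Xi_2\,dX
=-\int\big(\hat\theta\,\Xi_{11}+\hat\theta^2\,\Xi_{12}+\tfrac13\hat\theta^3\,\Xi_{22}\big)dX
+O(\tau^2L^{10}).
\end{equation}
For $W=v'/|q_S|$ the left side is $1+O(m^{10})$. For type I, it follows from \eqref{test} and
\eqref{interp} that $\int|\theta_2|\chi\,dX\ge c\tau L^{-8}$. Averaging over $z$ proves the first
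assertion.

For type II we may assume that $\E|b|\le m^{1.5}$. For $W=u'/|p_S|$ the left side of \eqref{test} is
$e^{a_S}\int\Gamma\chi\,\Xi_2\,dX+O(m^{10})$. By Lemma \ref{cost}(i), we have
$e^{a_S}\gamma_S\ge1+m/2$. Subtract the two instances of \eqref{test}, in which the angles differ
by $b$. Using \eqref{osc} and $\tau^2=m^{1.02}$, we get
\[
m/4\le C\int\varrho_z^2\,|b/\tau|\,\chi\,dX .
\]
By \eqref{interp} and averaging, $\E|b|\ge c\tau m^{13/9}L^{-8}$. This suffices, because
$0.51+\frac{13}9<1.955$.
\end{proof}

\begin{proof}[Proof of \eqref{gain}]
Put $x=w_2-w_1$ and $y=\theta_2-\theta_1$.

\medskip
{\bf Case 1.} $S$ is of type I. Let $V=\E\theta_2^2$ and $e_1=\tau^2m^{\nu/2}L^6$. By Lemma
\ref{upper}, $\E(\Gamma-\E\Gamma)^2\le C\tau^2L^4$. Together with \eqref{bal} and the bound on
$\delta_1$, this gives $|\E\theta_1|\le Ce_1$. The same two results give
\begin{gather*}
\E x=-\tfrac12V+O(e_1),\qquad\E y=O(e_1),\qquad\E y^2=V+O(e_1),\\
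\E(x^2+|xy|+s^{\nu-2}|y|^3)\le Cs^{\nu-2}\tau^3L^6\le Cs^{\nu-1}e_1 .
\end{gather*}
By Lemma \ref{lower}, $V\ge c\tau^2L^{-16}$, which is much larger than $e_1$. So Lemma
\ref{cost}(iv) yields
\[
\E\,\Phi(a,b)-\Phi(a_S,b_S)\le-\tfrac12(\Phi_a-\Phi_{bb})V+Cs^{\nu-1}e_1
\le-cs^{1+\nu}m^{2\nu}L^{-16}.
\]
This proves \eqref{gain}, since $1.96(1+\nu)+2\nu<1.98$.

\medskip
{\bf Case 2.} $S$ is of type II. Then $|b_S|\le2m^{1.96}$ and $\tau^4=m^{2.04}$. By \eqref{bal},
\eqref{osc} and Lemma \ref{upper},
\[
|\E x|\le\E|\theta_2^2-\theta_1^2|+C\,\E\big(|\Gamma-\gamma_S|\delta_1^2\big)+Cm^{20}
\le Cm^\beta\E|b|+Cm^{1.96}.
\]
Also $\E x^2\le C\tau^4L^8\le m^{1.96}$. Lemma \ref{cost}(iii) gives
\[
\E\,\Phi(a,b)-\Phi(a_S,b_S)\le Cm^{1.96}-(c-Cm^\beta)\E|b| .
\]
By Lemma \ref{lower}, this proves \eqref{gain}. The proof of Proposition \ref{step} is complete.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{continuum}}

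\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1. A radial pair.} Let $k_0$ be large. For $k\ge k_0$ put
\[
r_k=1/k,\qquad M_k=k^{-1.005},\qquad\mathcal A_k=\{r_{k+1}\le|x|\le r_k\}.
\]
Let $\gamma_k\ge0$ be a rescaled copy of a fixed smooth bump, with integral $1$ and support in the
middle third of $(r_{k+1},r_k)$. Put $\iota=1/(6K)$. Define $a$, $U$ and $V$ on $(0,r_{k_0}]$ by
\[
(\log V')'=\iota+\sum_k\gamma_k,\qquad-a'=1+4\sum_kM_k\gamma_k,\qquad U'=e^{-a}V',
\]
with $V'(r_{k_0})=e^{-k_0}$, $a(r_{k_0})=\kappa$ and $U(0)=V(0)=0$. Since $\sum M_k<\infty$, we have
$\kappa\le a\le2\kappa$ if $k_0$ is large. Thus $0<U<V$, and $\Phi(a,0)=e^{-a}$. On $\mathcal A_k$
both $U'$ and $V'$ are comparable to $e^{-k}$.

\medskip
{\bf Step 2. Cutting into admissible pairs.} Take $0\le\phi\in C_c^\infty(-1,1)$ with
$\sum_{j\in\mathbb Z}\phi(\cdot-j)=1$. The lattice $\mathcal Z=\{(20j+400l,j):j,l\in\mathbb Z\}$ is
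$20$-separated and contains $(0,20)$. The function
\[
P(y)=400\sum_{z\in\mathcal Z}\phi(y_1-z_1)\phi(y_2-z_2)
\]
has mean $1$ on every horizontal line. So there is a smooth $\mathcal Z$-periodic $\Psi$ with
$\partial_1^2\Psi=P-1$.

Let $T'$ be a large absolute constant. Choose $\ep_k$ comparable to $k^{-T'}$ with
$2\pi/(k\ep_k)\in20\mathbb Z$. In polar coordinates $(r,\vartheta)$ on $\mathcal A_k$, put
$y=(r,\vartheta/k)/\ep_k$ and
\[
u_1=U+\ep_k^2(1+4M_k)\gamma_kU'\Psi(y),\qquad v_1=V+\ep_k^2\gamma_kV'\Psi(y).
\]
With errors $O(k^C\ep_k)$, where $C$ does not depend on $T'$, we have
\[
\frac{Du_1}{U'}\approx\frac{Dv_1}{V'}\approx\frac x{|x|},\qquad
\frac{\DN u_1}{U'}\approx(1+4M_k)\gamma_kP+1+\iota,\qquad
\frac{\DN v_1}{V'}\approx\gamma_kP+\iota .
\]
Hence $\DN v_1>0$, and
\[
\DN u_1\ge\big(\Phi[Du_1,Dv_1]+M_k\big)\DN v_1+U'/2 .
\]
Let $d=3\ep_k/2$. The support of $\gamma_kP$ is covered by discs $B_d(z)$, centred at lattice
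points, such that the discs $B_{5d}(z)$ are disjoint and lie in the interior of $\mathcal A_k$. For
each of them, the pair
\[
\frac{u_1(z+dx)}{d\,U'(|z|)},\qquad\frac{v_1(z+dx)}{d\,U'(|z|)}\qquad(x\in B_5)
\]
is $(M_k,2\iota d)$-admissible. By Proposition \ref{complete}, it has an $A$-completion with
\begin{equation}\label{count}
\log A\le CM_k^{-0.99}\log k\le Ck^{0.995}\log k .
\end{equation}
Insert these completions, and call the resulting functions $\tilde u$ and $\tilde v$.

\medskip
{\bf Step 3. The source.} Put $A_k=\exp(k^{0.999})$, and enlarge $k_0$ if necessary. For each
$x\in\mathcal A_k$ with $k>k_0$ there is a constant $c_x\in(0,e^{-k}A_k]$ such that
\[
\cL\tilde v\le c_x\le\cL\tilde u\quad\text{in }B_{1/A_k}(x).
\]
In the discs $B_{19d/4}(z)$ this follows from \eqref{count}. Near the other points $\gamma_kP=0$,
and it follows from the formulas in Step 2.

The ratio $A_{k+1}/A_k$ is bounded. So there is a smooth partition of unity $\{\zeta_j\}$ with
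bounded overlap, subordinate to such discs with centres $x_j$, which satisfies
$|D^l\zeta_j|\le C_lA_k^l$ on $\mathcal A_k$. Put $f=\sum_jc_{x_j}\zeta_j$. Then $f>0$ and
$\cL\tilde v\le f\le\cL\tilde u$ away from the origin. Moreover
\[
|D^lf|\le C_le^{-k}A_k^{l+1}\quad\text{on }\mathcal A_k .
\]
So $f$ extends to a smooth function vanishing to infinite order at $0$.

On $\mathcal A_k$ we have $|\tilde u|+|\tilde v|\le Ce^{-k}A_k$. Hence both functions are continuous
at the origin, with value $0$. On the circles $|x|=r_k$ they equal $U(r_k)$ and $V(r_k)$, which are
$o(r_k^2)$. Therefore a test function touching either of them from above at $0$ has $D\varphi(0)=0$
and $D^2\varphi(0)\ge0$. One touching from below has $D\varphi(0)=0$ and $D^2\varphi(0)\le0$. As
$f(0)=0$, the viscosity inequalities hold at the origin too.

Let $R=r_{k_0+1}$, $u=\tilde u-U(R)$ and $v=\tilde v-V(R)$. Then $u=v=0$ on $\partial B_R$, and
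$u(0)>v(0)$. A dilation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuum}]
We work in $B_R$, before the dilation. Let $-V(R)\le c\le-U(R)$. By Theorem \ref{positive}, there
is a solution $w_k$ of $\cL w_k=f$ in $\{r_k<|x|<R\}$ which equals $c+U(r_k)$ on the inner circle
and $0$ on the outer circle. Comparison gives, in this annulus,
\[
\tilde u+c\le w_k\le\tilde v+c,\qquad|w_l-w_k|\le V(r_k)-U(r_k)\quad(l>k).
\]
So $w_k$ converges to a solution $w$ in the punctured disc, with zero boundary values. The first
pair of inequalities shows that $w$ is continuous at $0$, with $w(0)=c$. It also shows that
$w=c+o(r_k^2)$ on the circles $|x|=r_k$. As above, $w$ solves the equation at the origin.
\end{proof}

\section{Further discussion}

\begin{rem}
It is essential in our proof that the exponent $1.99$ in Proposition \ref{step} is less than $2$.
The margins $M_k$ must be summable, to keep $a$ in $[\kappa,2\kappa]$. At the same time the number
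of iterations in $\mathcal A_k$ must be $o(k/\log k)$, so that the decay $e^{-k}$ of the slopes
outweighs the concentration of the source. A compactness argument giving an unspecified positive
gain would not show that $f$ is bounded.
\end{rem}

Our source vanishes to infinite order at the origin and oscillates on very many scales near it.
The construction leaves the following question open.

\begin{ques}
Is the solution of \eqref{DP} unique when $f\ge0$ is real analytic in a neighbourhood of
$\overline\Omega$?
\end{ques}

\appendix
\section{Construction of the cost function}

\begin{proof}[Proof of Lemma \ref{cost}]
Let $c_*=\frac14e^{2(a_0-2)}$, and let $\kappa$ be small. Choose a smooth nondecreasing $\phi_1$ with
\[
\phi_1=e^{8\kappa}\ \text{ for }a\le3\kappa,\qquad\phi_1\ge e^{2a}\ \text{ for all }a,\qquad
\phi_1\ge e^{2a}+1\ \text{ for }a\ge\tfrac12 .
\]
Fix $\psi\in C_c^\infty(0,3)$ with $0\le\psi\le1$ and $\psi=1$ on $[1,2]$. Put
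$\phi_2(a)=\psi(a/\kappa)(e^{8\kappa}-e^{-a})$. Then $|\phi_2|+|\phi_2'|\le C_0$, with $C_0$
independent of $\kappa$. Put $\phi_3(a)=20C_0\kappa\,(2+\arctan(a/\kappa))$. With $s=|\sin b|$ and
$n(s)=1-e^{-s/\sqrt\kappa}$, define
\[
\Phi(a,b)=\phi_1(a)-\phi_2(a)\cos^2(b/2)+\phi_3(a)\,n(s)-c_*e^{-2a}(s+s^{1+\nu}).
\]
The third term is nonnegative, and the fourth is at least $-\frac12$. This gives $\Phi\ge\frac14$,
(i) and (ii).

At $s=0$, the coefficient of $s$ is
\[
\phi_3/\sqrt\kappa-c_*e^{-2a}\le80C_0\sqrt\kappa-c_*e^{-6}.
\]
We fix $\kappa$ so small that this is negative. Then $\Phi(a,\cdot)$ has concave corners at $0$ and
$\pi$, and (iii) follows.

Let $\mathcal H=\partial_a-\partial_b^2$. For $s>0$ we have $s_{bb}=-s$ and $s_b^2=1-s^2$. Clearly
$\mathcal H\phi_1\ge0$. The second term of $\Phi$ contributes at least $-C_0$, and only for
$0\le a\le3\kappa$. For the third term,
\[
\mathcal H(\phi_3n)\ge\phi_3'n+\kappa^{-1}\phi_3(1-n)(1-s^2)\ge0 .
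\]
For $0\le a\le3\kappa$ this is at least $2C_0n+40C_0(1-n)(1-s^2)\ge C_0$, because $n\le\frac12$
implies $s\le\sqrt\kappa$. Finally, for $t\in\{1,1+\nu\}$,
\[
\mathcal H(-e^{-2a}s^t)=e^{-2a}\big[(2-t)s^t+t(t-1)s^{t-2}(1-s^2)\big].
\]
Hence $\mathcal H\Phi\ge cs^{\nu-1}$. The bounds $|\Phi_{bb}|\le Cs^{\nu-1}$ and
$|\Phi_{bbb}|\le Cs^{\nu-2}$ are immediate.

Since $\Phi_a$ is Lipschitz, it suffices to prove the expansion in (iv) for $x=0$. If
$|y|\le s/2$, it is Taylor's formula. Suppose that $|y|>s/2$. We have $\Phi_{bb}\le\Phi_a\le C$
away from the corners, and the corners are concave. Therefore
$\Phi(a,b+y)\le\Phi+\Phi_by+Cy^2$. Since $(C+|\Phi_{bb}|)y^2\le C's^{\nu-2}|y|^3$, the expansion
follows.
\end{proof}

\end{document}
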